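\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{discussion}[thm]{Discussion}
\newtheorem{example}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ww}{\mathbf w}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Coker}{Coker}
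\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{The possible Betti tables of a homogeneous ideal in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every system of polynomial equations with integer coefficients we attach a table which, for any infinite field $K$, is the Betti table of a homogeneous ideal of $K[x,y,z]$ exactly when the system has a solution in $K$. In particular, recognizing the Betti tables of ideals of $\QQ[x,y,z]$ is equivalent to Hilbert's tenth problem over $\QQ$.
\end{abstract}
\maketitle

\section*{Introduction}

Which tables of integers are the graded Betti numbers of a homogeneous ideal in a polynomial ring? The aim of this paper is to prove that, from three variables on, this question is equivalent to that of solving arbitrary polynomial equations with integer coefficients in the ground field. The question is the counterpart for free resolutions of the one that Macaulay answered for Hilbert functions; see \cite[Question 0.1]{FR}, and \cite{Pe,RZ} for restrictions on the tables with a given Hilbert function.

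Several parts of it have numerical answers. The Hilbert--Burch theorem settles the case of two variables, and Gorenstein ideals of height three are treated in \cite{Di}. Herzog, Sharifan and Varbaro \cite{HSV} determined the possible extremal Betti numbers of an ideal in characteristic $0$, as well as the full tables of componentwise linear ideals in three variables. Componentwise linear ideals in more variables are the subject of \cite{ABG}. Up to rational multiples, all Betti tables of modules are described by Boij--S\"oderberg theory \cite{ES,BS}. None of these answers involves the arithmetic of the field. In the opposite direction, Erman \cite{Er1} found many lattice points of the Boij--S\"oderberg cone that are not Betti tables. The result closest to ours is due to Kunte \cite{Ku}, who exhibited a Betti table in five variables that occurs in characteristic $0$ but not in characteristic $2$. We know of no earlier table in three variables that occurs over one infinite field and not over another.

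\vspace{2mm}

Section \ref{secprel} collects the tools. In Section \ref{secwords} we consider chains of sheaves of finite length on $\PP^2$, in which each step adds or removes a finite scheme with a prescribed Betti table. Propositions \ref{wordmodule} and \ref{moduleideal} show that the existence of such a chain is equivalent to the existence of one ideal with one prescribed Betti table. We then prove two lemmas that extract geometry from the numerical data of a chain.

In Section \ref{secmain} we choose these data so that they force an arrangement of lines with a given matroid. The universality theorem of Mn\"ev and Sturmfels \cite{Mn,St} then leads from matroids to equations. This last step is the one used by Vakil \cite{Va} to produce arbitrary singularities on moduli spaces, and it underlies the results of \cite{Er2,Je} on Hilbert schemes of points. There it is enough to control a neighbourhood of one well chosen point. Here we must control every ideal with the given table, however degenerate, and most of the work goes into this.

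The main result is Theorem \ref{main}: from a finite system of polynomial equations over $\ZZ$ one can compute a table that occurs for an Artinian quotient of $K[x,y,z]$, with $K$ infinite, if and only if the system is solvable in $K$. Three is the least number of variables for which this can hold. As a consequence, the set of characteristics in which a table occurs can be any finite set of primes or the complement of one, and a number field is determined by the Betti tables that occur over it. Moreover, recognizing Betti tables over $\QQ$ is equivalent to Hilbert's tenth problem over $\QQ$, which is undecidable according to the recent preprint \cite{OA}. None of our proofs uses that preprint.

\section{Preliminaries}\label{secprel}

Let $K$ be a field and $S=K[x,y,z]$. A \emph{table} is a finitely supported family $(\beta_{i,j})$ of natural numbers, which we write as the polynomial $\beta=\sum\beta_{i,j}\sigma^i\tau^j$. A graded free complex has table $\beta$ if its $i$th term is $\bigoplus_jS(-j)^{\beta_{i,j}}$. The Betti table of a module $V$ is the table of its minimal free resolution, and then $\beta(-1,\tau)/(1-\tau)^3$ is the Hilbert series of $V$. For an ideal $I$ we always use the table of $S/I$. A table is \emph{ghost-free} if for each $j$ there is at most one $i$ with $\beta_{i,j}\ne0$. A complex with a ghost-free table is automatically minimal.

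By a theorem of Hermann \cite{He,Se}, the kernel of a matrix over a polynomial ring is generated by vectors whose degrees are bounded by a computable function of the number of variables, the size of the matrix and the degrees of its entries. The bound does not depend on the field. So for each table $\alpha$ we can compute an integer $h(\alpha)$, larger than all degrees occurring in $\alpha$, with the following property: \emph{a complex with table $\alpha$ that is acyclic in the degrees $<h(\alpha)$ is acyclic.}

\begin{lemma}\label{gap}
Let $\FF$ be a minimal free resolution with table $\alpha+\alpha'$, where only degrees $\ge h(\alpha)$ occur in $\alpha'$. Then the summands counted by $\alpha$ form an acyclic subcomplex $\FF'$. The quotient $\GG=\FF/\FF'$ has $H_i(\GG)=0$ for $i\ge2$, and there is an exact sequence
\[0\to H_1(\GG)\to H_0(\FF')\to H_0(\FF)\to H_0(\GG)\to0.\]
\end{lemma}
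\begin{proof}
These summands form a subcomplex for degree reasons, and it agrees with $\FF$ in the degrees $<h(\alpha)$. The rest is the long exact homology sequence.
\end{proof}

We write $\OO$ for the structure sheaf of $\PP^2$ and $(\OO_p,\mm_p)$ for the local ring at a point $p$. Forms are regarded as elements of $\OO_p$, up to units. A \emph{finite sheaf} is a coherent sheaf $T$ with finite support. We set $\ell_p(T)=\dim_KT_p$ and $\ell(T)=\sum_p\ell_p(T)$. The kernel of a form $F$ on $T$ is denoted by $T[F]$; it has the same length as $T/FT$. For coprime forms, $(F\cdot G)_p=\ell_p(\OO/(F,G))$ is the intersection multiplicity. We will often use that
\begin{equation}\label{colon}
(fJ+(g)):f=J\qquad\text{if $g\in J$ is coprime to $f$.}
\end{equation}

Only two kinds of finite schemes will appear. For $0<d<k$, a scheme has \emph{type $(d,k)$} if its Betti table is $(1+\sigma\tau^d)(1+\sigma\tau^k)$. Its ideal is then $(C,g)$, with coprime forms of degrees $d$ and $k$. We call $(C,g)$ its \emph{layer} and $C$ the \emph{curve} of the layer. For positive integers with $k''>k'+d'+d''$, a scheme has \emph{type $(d',k';d'',k'')$} if its Betti table is
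\[1+\sigma(\tau^{d'+d''}+\tau^{d''+k'}+\tau^{k''})+\sigma^2(\tau^{d'+d''+k'}+\tau^{d''+k''}).\]
Both tables are ghost-free, and a cyclic module with either of them is Cohen--Macaulay of dimension one. In the second case the inequality forces a zero in the Hilbert--Burch matrix, which therefore reads
\[\begin{pmatrix}g'&-C'&0\\ v&u&-C''\end{pmatrix}.\]
So the ideal of such a scheme $Z$ is a basic double link in the sense of \cite{LR}:
\begin{equation}\label{twolayer}
I_Z=(C'C'',\,C''g',\,g''),\qquad g''=ug'+vC',
\end{equation}
where $C',g',C'',g''$ have degrees $d',k',d'',k''$ and $\gcd(C',g')=\gcd(C'',g'')=1$. Conversely, any such forms define a scheme of this type. By \eqref{colon}, multiplication by $C''$ gives an exact sequence
\begin{equation}\label{layers}
0\to\OO/(C',g')\to\OO_Z\to\OO/(C'',g'')\to0.
\end{equation}
We call $(C',g')$ the \emph{lower layer} and $(C'',g'')$ the \emph{upper layer} of $Z$, with curves $C'$ and $C''$.

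In the next two lemmas $K$ is algebraically closed, $M$ and $G$ are coprime forms, $p$ is a point, and $\bar\OO=\OO_p/(M)$.

\begin{lemma}\label{bezout}
Let $X$ be a subquotient of $\bar\OO/(G)$ and $F$ a form coprime to $M$. Then $\ell(X/FX)\le(F\cdot M)_p$. In particular, $X$ is generated by at most $\deg M$ elements.
\end{lemma}
\begin{proof}
The module $X$ is a quotient of an ideal $\fa\subseteq\bar\OO$ of finite colength. Since $F$ is a nonzerodivisor on $\bar\OO$, we have $\bar\OO/\fa\cong F\bar\OO/F\fa$, and hence
\begin{equation}\label{exactlength}
\ell(\fa/F\fa)=(F\cdot M)_p.
\end{equation}
For the last assertion, let $F$ be a general line through $p$.
\end{proof}

\begin{lemma}\label{inclusion}
Let $\fa\subseteq\fa'$ be ideals of finite colength in $\bar\OO$, and let $X'\subseteq X''\subseteq\bar\OO/(G)$ be submodules with $X''/X'\cong\fa'/\fa$. If $F'$ kills $X'$ and $F''$ kills $(\bar\OO/(G))/X''$, then $F'F''\fa\subseteq G\fa'$.
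\end{lemma}
\begin{proof}
The class of $F''$ lies in $X''$. Let $\xi\in\fa'$ represent its image in $\fa'/\fa$. If $f\xi\in\fa$, then $fF''\in X'$, so $fF'F''\in(G)$. Let $\mathcal K$ be the total ring of fractions of $\bar\OO$. We have just seen that $\xi\mapsto F'F''/G$ defines a homomorphism $(\fa+(\xi))/\fa\to\mathcal K/\bar\OO$. The module $\mathcal K/\bar\OO$ is injective, because $\bar\OO$ is Gorenstein of dimension one. So the homomorphism extends to $\bar\OO/\fa$. This means that there is $\theta\in\mathcal K$ with $\theta\fa\subseteq\bar\OO$ and $F'F''/G\in\theta\xi+\bar\OO$. Therefore $(F'F''/G)\fa\subseteq(\xi)+\fa\subseteq\fa'$.
\end{proof}

Finally, a simple matroid of rank three on $\{1,\dots,r\}$ is \emph{representable} over $K$ if there are distinct lines $L_1,\dots,L_r$ in $\PP^2_K$ whose concurrent triples are exactly the dependent triples. We use the universality theorem in the form of \cite[Th\'eor\`eme I.14]{La} and \cite[Theorem 5.3]{Ca}: for every affine scheme $Y$ of finite type over $\ZZ$ there is a matroid of rank three whose realization space is an open subscheme of some $Y\times\mathbb A^N$ that maps onto $Y$. The matroid is constructed explicitly from the equations of $Y$, and we may replace it by its simplification. A nonempty open subset of an affine space over an infinite field has a rational point. So we have:

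\begin{thm}\label{mnev}
From a finite system of polynomial equations over $\ZZ$ one can compute a simple matroid of rank three that is representable over an infinite field $K$ if and only if the system has a solution in $K$.
\end{thm}

\section{Betti tables and chains of finite sheaves}\label{secwords}

\begin{definition}
A \emph{letter} consists of a sign and of one of the types defined in Section \ref{secprel}. Its \emph{length} is the length of a scheme of that type. A \emph{word} is a finite sequence of letters $E_1,\dots,E_\nu$ whose signed lengths add up to zero. A \emph{realization} of the word over $K$ consists of finite sheaves $0=T_0,T_1,\dots,T_\nu=0$ on $\PP^2_K$, schemes $Z_i$ of the type of $E_i$, and exact sequences
\begin{align*}
&0\to T_{i-1}\to T_i\to\OO_{Z_i}\to0&&\text{if $E_i$ is positive,}\\
&0\to\OO_{Z_i}\to T_{i-1}\to T_i\to0&&\text{if $E_i$ is negative.}
\end{align*}
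\end{definition}

Given a realization, we write $\OO_E$ for the structure sheaf attached to a letter $E$, and $\ell_p(E)$ for its length at $p$. The layers of a letter carry its sign.

\begin{prop}\label{wordmodule}
From a word one can compute a ghost-free table $\beta$, with $(1-\tau)^3$ dividing $\beta(-1,\tau)$, such that the word has a realization over an infinite field $K$ if and only if $\beta$ is the Betti table of an $S$-module.
\end{prop}
\begin{proof}
Let $\alpha_i$ be the table of the type of $E_i$, multiplied by $\sigma$ if $E_i$ is negative, and let $\ell_i$ be the length of $E_i$. Starting from $c_1=0$, set
\[\beta^{(i)}=\sum_{j\le i}\tau^{c_j}\alpha_j,\qquad c_{i+1}=\max\{h(\beta^{(i)}),\,c_i+\ell_i+3\},\qquad\beta=\beta^{(\nu)}.\]
This table is ghost-free. The divisibility holds because the signed lengths add up to zero.

Suppose that a module has Betti table $\beta$. Applying Lemma \ref{gap} repeatedly, we get acyclic subcomplexes $\FF^{(i)}$ of its resolution with tables $\beta^{(i)}$. Let $V^{(i)}=H_0(\FF^{(i)})$ and $\GG=\FF^{(i)}/\FF^{(i-1)}$. The Hilbert series shows that $\dim V^{(i)}\le1$ and that $V^{(\nu)}$ has finite length. If $E_i$ is negative, then $\GG_0=0$. So $V^{(i-1)}\to V^{(i)}$ is onto, and $\GG$ is, up to a shift, the minimal resolution of the kernel. If $E_i$ is positive, then $H_1(\GG)$ embeds in $V^{(i-1)}$ and also in $\Coker(\GG_2\to\GG_1)$. The latter module has projective dimension $\le1$, so its associated primes have height $\le1$. Thus $H_1(\GG)=0$, the map $V^{(i-1)}\to V^{(i)}$ is injective, and $\GG$ resolves the cokernel. The sheaves associated to the $V^{(i)}$ form a realization.

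Conversely, take a realization. As $K$ is infinite, we may assume that $z$ vanishes at no point of the supports. For each sheaf $T$ involved, $z$ acts bijectively on $\widehat T=\bigoplus_{j\in\ZZ}H^0(T(j))$, so $\Tor^S(\widehat T,K)=0$. Multiplication by $z^{c_i}$ embeds $Y_i=(S/I_{Z_i})(-c_i)$ in $\widehat\OO_{Z_i}$. The image is zero in the degrees $<c_i$ and everything in the degrees $\ge c_i+\ell_i$. Let $N_i$ be the preimage of $Y_i$ in $\widehat T_i$ if $E_i$ is positive, and let $N_i=\widehat T_{i-1}/Y_i$ if $E_i$ is negative. In both cases the dimensions of $\Tor^S(N_i,K)$ are given by $\tau^{c_i}\alpha_i$. Moreover, $N_i$ agrees with $\widehat T_{i-1}$ in the degrees $<c_i$ and with $\widehat T_i$ in the degrees $\ge c_i+\ell_i$. Hence the $N_i$ glue to a module $V$ of finite length that agrees with $N_i$ in the degrees $c_i-3\le j<c_{i+1}$. The Koszul complex computes $\Tor^S(V,K)_j$ from the components of degrees $j-3,\dots,j$. So $V$ has Betti table $\beta$.
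\end{proof}

To pass from modules to ideals we use a Bourbaki sequence, as in \cite{Br}. An additional generator of high degree makes the passage reversible.

\begin{prop}\label{moduleideal}
Let $\beta$ be the table attached to a word with at least two positive letters. One can compute a ghost-free table $\beta^*$, with $(1-\tau)^3$ dividing $\beta^*(-1,\tau)$, such that $\beta$ is the Betti table of an $S$-module if and only if $\beta^*$ is the Betti table of a quotient of $S$.
\end{prop}
\begin{proof}
Write $\beta=\sum_{i=0}^3\sigma^if_i(\tau)$ and $f_0=\tau^{a_1}+\dots+\tau^{a_n}$, so that $n\ge2$. Choose $c\ge h(\beta)$ such that $\kappa=(n-1)c-\sum a_i$ is positive. Set
\[\gamma=1+\tau^\kappa\bigl(\beta-f_0+(n-1)\sigma^2\tau^c\bigr),\qquad
\gamma'=1+\tau^\kappa\bigl(\sigma f_0+(n-1)\sigma^2\tau^c\bigr),\]
and let $\beta^*=\gamma+\sigma\tau^h\gamma'$, where $h=h(\gamma)$. This table is ghost-free. Let $\FF_i$ be the free module described by $f_i$, with basis $\epsilon_1,\dots,\epsilon_n$ for $i=0$. Let $P=S(-c)^{n-1}$, and let $\psi\colon P\to\FF_0$ send the $i$th basis vector to $x^{c-a_i}\epsilon_i-y^{c-a_{i+1}}\epsilon_{i+1}$. The ideal $J$ of maximal minors of $\psi$ contains powers of $x$ and of $y$. By the Hilbert--Burch theorem, $\Coker\psi\cong J(\kappa)$ and $S/J$ has table $\gamma'$. The divisibility follows, since $\beta^*=\tau^\kappa\beta+(1-\tau^h)\gamma'$ at $\sigma=-1$.

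Suppose that $\FF$ is a minimal resolution with table $\beta$, of a module $V$. Then $V$ vanishes in the degrees $\ge c$, so the image $N$ of $\FF_1\to\FF_0$ contains $\psi(P)$. Thus $N/\psi(P)=I(\kappa)$ for an ideal $I\subseteq J$ with $J/I\cong V(-\kappa)$. The mapping cone
\begin{equation}\label{cone}
0\to\FF_3\to\FF_2\oplus P\to\FF_1\to I(\kappa)\to0
\end{equation}
shows that $S/I$ has table $\gamma$. Since $z$ is a nonzerodivisor on $S/J$ and $z^h$ kills $J/I$, we have $I:z^h=J$. A second mapping cone shows that $S/(I+(z^h))$ has table $\beta^*$.

Conversely, let $S/I^*$ have table $\beta^*$. By Lemma \ref{gap} there is an ideal $I\subseteq I^*$ such that $S/I$ has table $\gamma$ and $I^*/I\cong(S/J')(-h)$, where $S/J'$ has table $\gamma'$. Clearly $I\subseteq J'$. The module $I(\kappa)$ has a resolution of the shape \eqref{cone}, and $J'(\kappa)$ is a quotient of $\FF_0$ that agrees with $\FF_0$ in the degrees $<c$. Lift the inclusion $I\subseteq J'$ to a map $\FF_1\to\FF_0$. All the $\FF_i$ are generated in degrees $<c$, so we obtain a complex $0\to\FF_3\to\FF_2\to\FF_1\to\FF_0$ that is acyclic in the degrees $<c$. It is acyclic because $c\ge h(\beta)$, and minimal because $\beta$ is ghost-free.
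\end{proof}

For the rest of this section $K$ is algebraically closed.

\begin{discussion}\label{pieces}
In a realization, the Schreier refinement records which part of a positive letter is removed by a given negative letter. Let $E=E_i$ be positive. For $j\ge i$, let $T_j^E$ be the image of $T_i$ in $T_j$ modulo the image of $T_{i-1}$. These are successive quotients of $T_i^E=\OO_E$. They end with $0$ and change only at negative letters. For a negative letter $B=E_j$ with $j>i$, set
\[X(E,B)=\ker(T_{j-1}^E\to T_j^E),\]
and set $X(E,B)=0$ if $B$ precedes $E$. Then $\OO_E$ has an increasing filtration whose factors are the $X(E,B)$, with $B$ running through the negative letters in their order. Intersecting $\OO_B\subseteq T_{j-1}$ with the images of the $T_i$, we see that $\OO_B$ has an increasing filtration whose factors are the $X(E,B)$, with $E$ running through the positive letters.
\end{discussion}

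The next lemma says that the layers of a realization nearly cancel along each curve, with an error that does not depend on the degrees of the forms $g$.

\begin{lemma}\label{balance}
In a realization, let $\delta$ be the sum of the degrees of the curves of all layers. Then for every irreducible form $\Gamma$,
\[\Bigl|\sum_{\text{layers }(C,g)}\pm\ord_\Gamma(C)\deg g\Bigr|\le2\delta^4.\]
\end{lemma}
\begin{proof}
By \eqref{layers} we may refine the chain so that each step adds or removes a single layer. Write the product of all the curves as $\Gamma^\mu H$, with $H$ coprime to $\Gamma$. This product kills every sheaf in the chain. Set $\lambda(T)=\ell(T/\Gamma^\mu T)$. For a step $0\to T'\to T\to T''\to0$, the number $\lambda(T')+\lambda(T'')-\lambda(T)$ is the length of the image of the connecting map $T''[\Gamma^\mu]\to T'/\Gamma^\mu T'$. This image is $(T'\cap\Gamma^\mu T)/\Gamma^\mu T'$, so it is killed by $\Gamma^\mu$ and by $H$. It is a subquotient of both $T'$ and $T''$, one of which is a layer. By Lemma \ref{bezout} it is locally generated by $\delta$ elements, so its length is at most $\delta\,\ell(\OO/(\Gamma^\mu,H))\le\delta^3$.

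Now let $(C,g)$ be a layer and $o=\ord_\Gamma(C)$. The kernel of the surjection $\OO/(\Gamma^\mu,C,g)\to\OO/(\Gamma^o,g)$ is a quotient of $\OO/(\Gamma^{\mu-o},C/\Gamma^o)$. Hence $\lambda(\OO/(C,g))$ differs from $o\deg\Gamma\deg g$ by at most $\delta^2$. We conclude by summing over the steps, of which there are at most $\delta$.
\end{proof}

The following lemma forces the two layers of a scheme to be cut out by the same equation near a point. Its hypothesis allows an error $\Delta$, but its conclusion is exact.

\begin{lemma}\label{rigid}
Let $Z$ be as in \eqref{twolayer} and let $s>\Delta\ge0$ be integers. Let $p$ be a point with $C',C''\in\mm_p^{\Delta+1}$, and let $M$ be a form that vanishes at $p$ and is coprime to $C'C''$. Suppose that a submodule $U\subseteq\OO_{Z,p}$ has a filtration with $s$ factors, each a subquotient of some $\OO_p/(M,G)$ with $G$ coprime to $M$, and that
\[\ell(U)\ge s\,(C'C''\cdot M)_p-\Delta.\]
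Then $\OO_{Z,p}=\OO_p/(C'C'',g'')$.
\end{lemma}
\begin{proof}
Write the stalk of \eqref{layers} as $0\to A'\to A\to A''\to0$. Since $C'$ kills $A'$, we can form the submodule $H=A[C']/A'$ of $A''$. As $g'$ is a nonzerodivisor modulo $C'$,
\begin{equation}\label{lengthH}
\ell(H)=\ell(\OO_p/(C',C''g',ug'))-\ell(\OO_p/(C',g'))=\ell(\OO_p/(C',C'',u)).
\end{equation}
Let $U'=U\cap A'$ and $U''=U/U'$. Then $U''\subseteq A''[M^s]$, and $\ell(A''[M^s])\le s(C''\cdot M)_p$. Furthermore $H\cap U''=U[C']/U'$, and $\ell(U[C'])=\ell(U/C'U)\le s(C'\cdot M)_p$ by Lemma \ref{bezout}. Therefore
\begin{align*}
\ell(H[M^s])&\le\ell(H\cap U'')+\ell(A''[M^s]/U'')\\
&\le s(C'\cdot M)_p-\ell(U')+s(C''\cdot M)_p-\ell(U'')\le\Delta.
\end{align*}
A submodule of $H$ of length $\Delta+1$ would be killed by $M^s\in\mm_p^{\Delta+1}$. So there is none, and $\ell(H)\le\Delta$. If $u$ were in $\mm_p$, then \eqref{lengthH} would give $\ell(H)\ge\ell(\OO_p/(\mm_p^{\Delta+1},u))>\Delta$. Hence $u$ is a unit at $p$, and the generator $C''g'$ in \eqref{twolayer} is redundant there.
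\end{proof}

\section{The Betti tables of ideals in three variables}\label{secmain}

Fix a simple matroid $\M$ of rank three on $\{1,\dots,r\}$. We are going to construct a word $\ww(\M)$ whose realizations produce representations of $\M$.

Let $P_2,\dots,P_m$ be the flats of rank two, and set $P_1=\{1\}$. Choose distinct primes $\pi_1,\dots,\pi_r$ and let $\pi$ be their product. For $a\ge2$ choose integers $v_{a,b}$, $1\le b\le r$, such that
\[v_{a,b}=0\ \text{ for }b\notin P_a,\qquad\sum_{b\in P_a}v_{a,b}=-1,\qquad\pi_c\mid v_{a,b}\ \text{ for }c\in P_a,\ c\ne b.\]
This is possible because the numbers $\prod_{c\in P_a\setminus\{b\}}\pi_c$, for $b\in P_a$, have no common factor. Set $v_{1,1}=-1$, $v_{1,2}=1$ and $v_{1,b}=0$ for $b>2$, so that the middle condition holds for $a=1$ too. Put
\[q_a=\pi^a,\qquad\Delta=q_1+\dots+q_m,\qquad s=\Delta+1,\]
and let $Q$ be a multiple of $q_{m+1}$ with $Q-q_a|v_{a,b}|>\Delta$ for all $a$ and $b$.

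The word has a positive letter $W_a$ of type $(1,q_a)$ for each $a=1,\dots,m$. To each layer of the remaining letters we attach two monomials $C$ and $g$ in graded symbols. The type of the letter is given by the degrees of these monomials, and \emph{only the degrees are part of the word}. The symbols $L_1,\dots,L_r$ have degree $1$, and the symbols $M_1,\dots,M_m$ have degrees $e_1,\dots,e_m$ specified below. The letters and their curves are the following.
\begin{itemize}
\item For each $b$ there are $Q+1$ positive two-layer letters \emph{of index $0$}, with $C'=L_b^{Q-1}$ and $C''=L_b^{Q+1}$.
\item For each $a$ there is one positive two-layer letter $A_a$ \emph{of index $a$}, with
\[C'=\prod_{b=1}^rL_b^{Q-q_av_{a,b}},\qquad C''=\prod_{b=1}^rL_b^{Q+q_av_{a,b}}.\]
\item For each $b$ there are $Q+2m$ negative one-layer letters with curve $L_b^Q$, called \emph{$D$-letters}.
\item For each $a$ there are a positive letter $R_a$ and negative letters $B_{a,1},\dots,B_{a,s+1}$, all with one layer and with curve $M_a$.
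\end{itemize}
They are arranged in the order
\begin{gather*}
(\text{letters of index }0),\quad R_1,B_{1,1},\dots,B_{1,s},A_1,\quad\dots,\quad R_m,B_{m,1},\dots,B_{m,s},A_m,\\
(D\text{-letters}),\quad W_1,B_{1,s+1},\quad\dots,\quad W_m,B_{m,s+1}.
\end{gather*}
Let $\Phi_{a,j}$ be the product of the $C'C''$ over the two-layer letters that precede $B_{a,j}$. It is a $Q$th power. Let $\Phi=\Phi_{a,s+1}$ be the product over all two-layer letters. Define recursively
\begin{equation}\label{defe}
F_{a,j}=\Phi_{a,j}M_1\cdots M_{a-1},\qquad e_a=1+(s+1)\deg F_{a,s+1}.
\end{equation}
Note that $e_a>4\Delta$.

It remains to define the monomials $g$. The \emph{ratio} of a set of layers, not belonging to the $W_a$, is the product of the curves of its positive members divided by the product of the curves of its negative members. A \emph{relation} is a nonempty set of ratio $1$ that contains the upper layer of a letter whenever it contains the lower one. The following sets are relations.
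\begin{itemize}
\item[(R1)] Any $Q$ upper layers of index $0$ on $L_b$, with any $Q+1$ of the $D$-letters on $L_b$.
\item[(R2)] The upper layer of $A_a$ together with, for each $b$, $j_b$ upper layers of index $0$ on $L_b$ and the appropriate number (at most $Q+1$) of $D$-letters on $L_b$. Here $0\le j_b<Q$ and $j_b\equiv-q_av_{a,b}\pmod Q$.
\item[(R3)] Both layers of a two-layer letter, with two $D$-letters on each $L_b$ dividing its curves.
\item[(R4)] The pairs $\{R_a,B_{a,j}\}$.
\end{itemize}
We also need sets $\Theta_1,\dots,\Theta_m$ that are not relations. The set $\Theta_a$ consists of the upper layer of $A_a$, both layers of each $A_c$ with $c>a$, and $2(m-a)+1$ of the $D$-letters on each $L_b$. For $a=1$ we add to it $Q-q_1$ upper layers of index $0$ on $L_2$ and $Q-q_1+1$ further $D$-letters on $L_2$. Then for every $a$,
\begin{equation}\label{ratio}
\text{the ratio of $\Theta_a$ is }\prod_{b\in P_a}L_b^{q_av_{a,b}},\text{ which has degree }-q_a.
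\end{equation}
Introduce symbols $t_1,\dots,t_m$ and a symbol $t_\rho$ for each relation $\rho$, all of degree $1$. For a layer $E$ set
\begin{equation}\label{defg}
g_E=g_E^0\prod_{a:\,E\in\Theta_a}t_a\prod_{\rho:\,E\in\rho}t_\rho^{n_\rho},\qquad
g_E^0=\begin{cases}
\prod_{(a,j):\,B_{a,j}\text{ follows }E}M_a&\text{in a two-layer letter,}\\
1&\text{for a $D$-letter,}\\
\prod_{c>a}M_c^{s+1}&\text{for }R_a,\\
F_{a,j}&\text{for }B_{a,j}.
\end{cases}
\end{equation}
Here the $n_\rho$ are the distinct powers $\Lambda,\Lambda^2,\dots$ of an integer $\Lambda>2\delta^4+\delta k+2\delta$, where $\delta$ is the sum of the degrees of the curves of all layers, including those of the $W_a$, and $k=q_m+m+\max_E\deg g_E^0$.

Every layer lies in a relation, so $\deg g\ge\Lambda>\deg C$. In a two-layer letter $g'$ divides $g''$, and the quotient has degree at least $\Lambda$ by (R1) or (R2). So the degrees do define types. The signed lengths add up to zero. Indeed, each $t_\rho$ contributes $0$, each $t_a$ contributes $-q_a$, which is cancelled by $W_a$, and the $g_E^0$ contribute $\sum_{a,j}e_a\deg F_{a,j}$ with each sign. This completes the definition of $\ww(\M)$.

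\begin{discussion}
Here is how the word works. The relations force the curves of a realization to be the intended ones. The letters $B_{a,1},\dots,B_{a,s}$ allow us to apply Lemma \ref{rigid} to the letters of index $<a$ at every point of $M_a$, so their lengths there are multiples of $Q$. The scheme $W_a$ will turn out to sit at a single point of $M_a$, and modulo $q_{a+1}$ only $A_a$ can compensate its length. For this, all lines of the flat $P_a$ must pass through that point. The index $a=1$ serves to prevent all the lines from coinciding.
\end{discussion}

\begin{lemma}\label{curves}
For every realization of $\ww(\M)$ over a field $K$ there are linear forms $L_b\in S$ and forms $M_a\in S$ of degree $e_a$ such that the curve of each layer outside the $W_a$ is, up to a scalar, the monomial attached to it.
\end{lemma}
\begin{proof}
Let $\Gamma$ be an irreducible form over the algebraic closure. For a relation $\rho$, let $o_\rho$ be the signed sum of the $\ord_\Gamma(C)$ over the actual curves of the members of $\rho$. Then $|o_\rho|\le\delta$, and Lemma \ref{balance} gives $|\sum_\rho o_\rho n_\rho|\le2\delta^4+\delta k$. If some $o_\rho$ were nonzero, the largest such power $n_\rho$ would make the left side at least $\Lambda-2\delta$, which is too large. So every relation holds for the actual curves, up to a scalar.

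Comparing relations (R1) that differ in one member, we see that for fixed $b$ all upper layers of index $0$ have the same curve $U_b$, and all $D$-letters have the same curve $V_b$. Moreover $U_b^Q=V_b^{Q+1}$ up to a scalar. By unique factorization in $S$, we may write $V_b=L_b^Q$ and $U_b=L_b^{Q+1}$ with $L_b$ linear. Let $M_a$ be the curve of $R_a$. Now (R2), (R3) and (R4) determine the remaining curves.
\end{proof}

At this stage the lines $L_b$ may coincide, and the $M_a$ are arbitrary forms. Fix a realization over an algebraically closed field, and let $(M_a,G_a)$ and $(M_a,G_{a,j})$ be the ideals of $R_a$ and $B_{a,j}$. A relation contains exactly one of the $B_{a,j}$ if it contains $R_a$, and none otherwise. So by \eqref{defg} the two forms
\begin{equation}\label{samedegree}
\Psi_a=G_a\prod_{j=1}^{s+1}F_{a,j}\qquad\text{and}\qquad\Psi_a'=\prod_{j=1}^{s+1}G_{a,j}\prod_{c>a}M_c^{s+1}
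\end{equation}
have the same degree.

Call $(E,B_{a,j})$ a \emph{special pair} if $E$ is a two-layer letter preceding $B_{a,j}$, or if $E=R_c$ with $c<a$. Set $C_E=C'C''$ in the first case and $C_E=M_c$ in the second. Then $C_E$ kills $\OO_E$, and $F_{a,j}$ is the product of the $C_E$ over the special pairs $(E,B_{a,j})$. The \emph{defect} of a special pair is
\[\df(E,B_{a,j})=e_a\deg C_E-\ell(X(E,B_{a,j})).\]
If $M_a$ is coprime to $C_E$, then the defect is the sum over all points $p$ of the numbers $(C_E\cdot M_a)_p-\ell_p(X(E,B_{a,j}))$, which are nonnegative by Lemma \ref{bezout}.

\begin{lemma}\label{exact}
For every $a$, the form $M_a$ is coprime to $F_{a,s+1}$, and $\Psi_a\equiv\lambda\Psi_a'\pmod{M_a}$ for a scalar $\lambda\ne0$. The defects of the special pairs whose first member is a two-layer letter add up to at most $\Delta$.
\end{lemma}
\begin{proof}
Let $\I_a$ be the set of the letters $R_c$ and $B_{c,j}$ with $c\ge a$. Since the forms \eqref{samedegree} have equal degrees, the total length of the negative letters of $\I_a$ exceeds that of its positive letters by
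\[\sum_{c\ge a}e_c\Bigl(\sum_j\deg F_{c,j}-(s+1)\sum_{c'>c}e_{c'}\Bigr)=\sum e_c\deg C_E,\]
where the last sum is over the special pairs $(E,B_{c,j})$ with $E\notin\I_a$ and $B_{c,j}\in\I_a$. By Discussion \ref{pieces}, the same excess equals
\[\sum_{E\notin\I_a,\,B\in\I_a}\ell(X(E,B))-\sum_{E\in\I_a,\,B\notin\I_a}\ell(X(E,B)).\]
A nonzero term of the first sum comes from a special pair or from one of the $W_c$, whose total length is $\Delta$. Hence
\begin{equation}\label{cut}
\sum_{\substack{(E,B)\text{ special}\\E\notin\I_a,\,B\in\I_a}}\df(E,B)+\sum_{E\in\I_a,\,B\notin\I_a}\ell(X(E,B))\le\Delta.
\end{equation}
For $a=1$ this gives the last assertion.

We prove the other two by descending induction on $a$. By the induction hypothesis, all terms of \eqref{cut} for $\I_{a+1}$ are nonnegative, and $\Psi_a'$ is coprime to $M_a$. The filtration of $\OO_{R_a}$ from Discussion \ref{pieces} corresponds to a chain of ideal sheaves of $\OO/(M_a)$ that increases from $(G_a)$ to $(1)$. It has one step $\fa\subseteq\fa'$ for each negative letter $B$, with $\fa'/\fa\cong X(R_a,B)$. If $B=B_{c,j}$ with $c>a$, then $M_c\fa'\subseteq\fa$, and $\fa/M_c\fa'$ has length $\df(R_a,B)$ by \eqref{exactlength}.

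Call \emph{error sheaves} these quotients $\fa/M_c\fa'$, the $X(R_c,B_{a,j})$ with $c>a$, and the $X(W_c,B_{a,j})$. The first two kinds have total length at most $\Delta$, by \eqref{cut} for $\I_{a+1}$. So the total length $n$ of all error sheaves is at most $2\Delta$. Let $p_1,\dots,p_n$ be the supports of their composition factors, and let $\omega$ be a product of $n$ linear forms, the $i$th of which vanishes at $p_i$. Then $\omega$ is a product of factors, one killing each error sheaf. Let $\omega_B$ be the product of the factors that belong to the letter $B$. At the step of $B$ we have
\[\omega_BF_{a,j}\,\fa\subseteq G_{a,j}\,\fa'\quad\text{if }B=B_{a,j},\qquad\quad
\omega_B\,\fa\subseteq M_c\,\fa'\quad\text{if }B=B_{c,j},\ c>a.\]
The second inclusion is clear. The first is Lemma \ref{inclusion}, applied at each point to the filtration of $\OO_B$: apart from $X(R_a,B)$, each factor of that filtration is an error sheaf or comes from a special pair $(E,B)$ and is killed by $C_E$. At all other steps we only use $\fa\subseteq\fa'$.

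Combining the steps, we find that $\omega\Psi_a$ lies in $(M_a,\Psi_a')$ at every point. This ideal is a complete intersection, hence saturated. So $\omega\Psi_a\equiv f\Psi_a'\pmod{M_a}$ for a form $f$ of degree $n$. Make two choices $\omega,\tilde\omega$ that are coprime to each other and to $M_a$, and let $f,\tilde f$ be the resulting forms. Then $M_a$ divides $\tilde\omega f-\omega\tilde f$, which has degree $2n\le4\Delta<e_a$ and must vanish. Thus $f=\lambda\omega$ for a scalar $\lambda$, and $\Psi_a\equiv\lambda\Psi_a'$. If $\lambda=0$, then $M_a$ divides $\prod_jF_{a,j}$, contrary to \eqref{defe}. So $\lambda\ne0$. Therefore $\Psi_a$ is coprime to $M_a$, and so is its factor $F_{a,s+1}$.
\end{proof}

\begin{prop}\label{necessary}
If $\ww(\M)$ has a realization over a field $K$, then $\M$ is representable over $K$.
\end{prop}
\begin{proof}
We show that the lines of Lemma \ref{curves} represent $\M$. For this we may extend scalars to the algebraic closure. By Lemma \ref{exact}, $(\Psi_a\cdot M_a)_p=(\Psi_a'\cdot M_a)_p$ at every point $p$. When we sum over $a$, the terms $(M_c\cdot M_a)_p$ cancel, and we get
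\[\sum_{a,j}\ell_p(B_{a,j})-\sum_a\ell_p(R_a)=\sum_{a,j}(\Phi_{a,j}\cdot M_a)_p\equiv0\pmod Q.\]
The length of a $D$-letter at $p$ is a multiple of $Q$ as well. The signed lengths of all letters at $p$ add up to zero. So, with $\mu(p)=\sum_a\ell_p(W_a)$,
\begin{equation}\label{congruence}
\mu(p)+\sum_{A\text{ two-layer}}\ell_p(A)\equiv0\pmod Q.
\end{equation}

Let $\Omega_a$ be the zero set of $M_a\cdots M_m$. We claim that $Q$ divides $\ell_p(A)$ if $p\in\Omega_a$ and $A$ has index $i<a$. We may assume that $p$ lies on one of the lines of $A$, and then $C',C''\in\mm_p^{\Delta+1}$ by the choice of $Q$. Let $c>i$ be the least index for which $M_c$ vanishes at $p$. The negative letters between $A$ and $B_{c,1}$ are zero at $p$. Hence the stalks of $X(A,B_{c,1}),\dots,X(A,B_{c,s})$ are the factors of a submodule $U\subseteq\OO_{A,p}$. Lemma \ref{exact} gives $\ell(U)\ge s(C'C''\cdot M_c)_p-\Delta$. By Lemma \ref{rigid}, $\ell_p(A)=(C'C''\cdot g'')_p$. This proves the claim, as $C'C''$ is a $Q$th power.

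For the letter $A_a$, with its forms $g'$ and $g''$, set $n_{a,b}(p)=(L_b\cdot g'')_p-(L_b\cdot g')_p$. By \eqref{layers}, $\ell_p(A_a)\equiv q_a\sum_bv_{a,b}n_{a,b}(p)\pmod Q$. So \eqref{congruence} and the claim give
\begin{equation}\label{level}
\mu(p)+q_a\sum_bv_{a,b}\,n_{a,b}(p)\equiv0\pmod{q_{a+1}}\qquad\text{for }p\in\Omega_a.
\end{equation}
In particular, $q_a$ divides $\mu(p)$ on $\Omega_a$.

The only negative letters after $W_a$ are the $B_{c,s+1}$ with $c\ge a$, so $W_a$ is supported on $\Omega_a$. Therefore $\sum_{p\in\Omega_a}\mu(p)=q_a+\dots+q_m+\eta$, where $\eta$ is the total length of $W_1,\dots,W_{a-1}$ on $\Omega_a$. Since $q_a$ divides $\eta$ and $\eta\le q_1+\dots+q_{a-1}<q_a$, we have $\eta=0$. It follows that the $W_a$ have pairwise disjoint supports. The length of $W_a$ at each point is then a multiple of $q_a$, so $W_a$ is supported at a single point $p_a$. The points $p_1,\dots,p_m$ are distinct, and \eqref{level} becomes
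\[1+\sum_bv_{a,b}\,n_{a,b}(p_a)\equiv0\pmod\pi.\]
For $a=1$ this shows that $n_{1,1}(p_1)\ne n_{1,2}(p_1)$, so the lines $L_1$ and $L_2$ are different. For $a\ge2$ and $c\in P_a$, reduction modulo $\pi_c$ shows that $n_{a,c}(p_a)\ne0$, so $L_c$ passes through $p_a$.

Write $p_{bc}$ for the point attached to the flat spanned by two elements $b\ne c$. Suppose that $L_b$ and $L_c$ are the same line. If $d$ is outside their flat, then $L_d$ contains the two distinct points $p_{bd}$ and $p_{cd}$ of that line, so it is the same line again. Such a $d$ exists. Repeating the argument with the pair $b,d$, we find that all the lines coincide, which is false. So the lines are distinct. A dependent triple lies in a flat $P_a$, and its lines meet at $p_a$. If $\{b,c,d\}$ is independent, then $L_c$ and $L_d$ meet $L_b$ at the distinct points $p_{bc}$ and $p_{bd}$.
\end{proof}

\begin{prop}\label{sufficient}
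If $\M$ is representable over an infinite field $K$, then $\ww(\M)$ has a realization over $K$.
\end{prop}
\begin{proof}
Let $L_1,\dots,L_r$ be a representation and $L=L_1\cdots L_r$. For $a\ge2$ let $p_a$ be the common point of the lines of $P_a$, and let $p_1$ be a rational point that lies on $L_1$ and on no other $L_b$. We give values to the other symbols.

First choose general lines $t_a$ through $p_a$, so that the sets $V(t_a,L)$ are finite and pairwise disjoint. Each point of $V(t_a,L)$ other than $p_a$ then lies on a single line $L_b$, and $b\notin P_a$. Let $z_a$ be another line through $p_a$. For $a=1,\dots,m$ in turn, set
\[M_a=t_aw_a+z_a^{e_a},\]
with $w_a$ a general form of degree $e_a-1$. In particular $w_a(p_a)\ne0$. A general curve of this kind avoids any given finite set that does not contain $p_a$. So we can arrange that the sets
\[V(t_a,L)\setminus\{p_a\},\qquad V(M_a,L),\qquad V(M_c,M_a)\quad(c<a)\]
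are finite and pairwise disjoint. Finally choose general lines $t_\rho$, so that the sets $V(t_\rho,LM_1\cdots M_m)$ are finite, pairwise disjoint, and disjoint from the previous ones.

The monomials $C$ and $g$ now define schemes of the required types, and we give $W_a$ the ideal $(t_a,z_a^{q_a})$. All these schemes are supported on the sets just listed. It suffices to construct the chain at each point $p$ separately. By \eqref{colon}, a finite module $\OO_p/(f,g)$ has a filtration with factors $\OO_p/(f_i,g)$, in any order, for each factorization $f=\prod f_i$. So it can be built up, or taken apart, according to any factorization of $f$ or of $g$.

\emph{Case 1: $p\in V(t_\rho,LM_1\cdots M_m)$.} The layers present at $p$ are the members of $\rho$ whose curve $C$ passes through $p$, and their ideals are $(C,t_\rho^{n_\rho})$. A letter with both layers present has ideal $(C'C'',t_\rho^{n_\rho})$. The positive layers precede the negative ones, and the curves of the two groups have the same product $f$. We build up $\OO_p/(f,t_\rho^{n_\rho})$ with the first group and take it apart with the second.

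\emph{Case 2: $p\in V(t_a,L)$ and $p\ne p_a$.} By \eqref{ratio} the ratio of $\Theta_a$ is a unit at $p$. We argue as in Case 1, with $\Theta_a$ and $t_a$ in place of $\rho$ and $t_\rho^{n_\rho}$.

\emph{Case 3: $p\in V(M_c,M_a)$ with $c<a$.} Only $R_c$ and the $B_{a,j}$ are present. The first gives $\OO_p/(M_c,M_a^{s+1})$, and each of the $s+1$ others removes a copy of $\OO_p/(M_c,M_a)$.

\emph{Case 4: $p\in V(M_a,L)$ and $p\ne p_a$.} The letters of index $<a$ have ideals $(C'C'',M_a^{s+1})$ and build up $\OO_p/(\Phi_{a,1},M_a^{s+1})$. The letters $B_{a,1},\dots,B_{a,s}$ reduce this to $\OO_p/(\Phi_{a,1},M_a)$. The letters of index $\ge a$ have ideals $(C'C'',M_a)$ and extend it to $\OO_p/(\Phi,M_a)$, which is removed by $B_{a,s+1}$.

\emph{Case 5: $p=p_a$.} Write $t=t_a$, $\zeta=z_a$ and $q=q_a$. If we replace $M_a$ by $t$ in the generators of the ideal of a letter at $p$, we get an ideal of colength at most $(s+1)\deg\Phi<e_a$. It contains $\mm_p^{e_a-1}$, and $M_a\equiv w_at\pmod{\mm_p^{e_a}}$. By Nakayama's lemma the replacement does not change the ideal. So, as in Case 4, we reach $\OO_p/(\Phi_{a,1},t)$ after $B_{a,s}$.

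The letter $A_a$ has ideal $(C'C'',C''t,t^2)$. With it we pass to the quotient by $(\Phi_{a,1}C'C'',C''t,t^2)$. A letter $A_c$ with $c>a$ has ideal $(C'C'',t^2)$. With it we pass from the quotient by the current ideal $J$ to the quotient by $C'C''J+(t^2)$. In both cases the map is multiplication by $C'C''$, which is injective by \eqref{colon} and has the right cokernel. After $A_m$ we have $\OO_p/J$, where
\[J=(\Phi,\,Ht,\,t^2)\]
and $H$ is the product of the upper curve of $A_a$ and of both curves of all $A_c$ with $c>a$.

The ring $\OO_p/(t)$ is a discrete valuation ring, in which $\zeta$ and the $L_b$ with $b\in P_a$ are uniformizers. There are $n=|P_a|(2(m-a)+1)\ge2$ $D$-letters present at $p$, each with ideal $(\zeta^Q,t)$. By \eqref{ratio}, $H$ has valuation $nQ-q$. Fix $b\in P_a$ and set $J'=(\Phi/L_b^q,t)$. Since $H$ divides $\Phi/L_b^q$, the module $Y=J'/J$ is killed by $t$. Let $y_1$ and $y_2$ be the classes of $t$ and $\Phi/L_b^q$ in $Y$. As $J:t=(H,t)$, the submodule generated by $y_1$ has length $nQ-q$. The quotient of $Y$ by it has length $q$, and $\zeta^qy_2=0$. Consequently
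\[\zeta^{(n-1)Q-q}y_1+y_2\]
generates a submodule of length $Q$, and the quotient of $Y$ by this submodule is cyclic of length $(n-1)Q$. So $Y$ has a filtration with $n$ factors $\OO_p/(\zeta^Q,t)$, and the $D$-letters take us to $\OO_p/J'$. Multiplication by $L_b^q$ embeds this module in $\OO_p/(\Phi,t)$ with cokernel $\OO_{W_a}$. Finally $B_{a,s+1}$ removes $\OO_p/(\Phi,t)$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
From polynomials $f_1,\dots,f_k\in\ZZ[X_1,\dots,X_N]$ one can compute a ghost-free table $\beta$ such that, for every infinite field $K$, the following are equivalent:
\begin{itemize}
\item[\rm(i)] The polynomials $f_1,\dots,f_k$ have a common zero in $K^N$.
\item[\rm(ii)] There is an $(x,y,z)$-primary homogeneous ideal $I\subset K[x,y,z]$ such that $K[x,y,z]/I$ has Betti table $\beta$.
\item[\rm(iii)] For some $n$, there is a finitely generated graded $K[x_1,\dots,x_n]$-module with Betti table $\beta$.
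\end{itemize}
\end{thm}
\begin{proof}
Let $\M$ be the matroid given by Theorem \ref{mnev}. Let $\beta$ be the table obtained from $\ww(\M)$ by applying Proposition \ref{wordmodule} and then Proposition \ref{moduleideal}. Since $(1-\tau)^3$ divides $\beta(-1,\tau)$, a module with this table has codimension at least $3$.

(i) $\iff$ (ii). By Propositions \ref{necessary} and \ref{sufficient}, condition (i) holds if and only if $\ww(\M)$ has a realization over $K$. By Propositions \ref{wordmodule} and \ref{moduleideal}, this is equivalent to (ii).

(ii) $\iff$ (iii). One implication is trivial. A module as in (iii) is cyclic and has projective dimension $3$, so it is Cohen--Macaulay of codimension $3$. Its quotient by $n-3$ general linear forms satisfies (ii).
\end{proof}

There is a reduction in the other direction as well. For given $\beta$ and $n$, consider the coefficients of homogeneous matrices of the shape prescribed by $\beta$. That the matrices form a minimal complex is expressed by equations over $\ZZ$. By Hermann's bound, acyclicity is expressed by finitely many rank conditions. Inequations can be turned into equations with new variables. So $\beta$ occurs over $K$ if and only if one of finitely many computable systems over $\ZZ$ is solvable in $K$.

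\begin{corollary}\label{consequences}
\begin{itemize}
\item[\rm(a)] Two infinite fields admit the same Betti tables of ideals in three variables if and only if the same systems of equations over $\ZZ$ are solvable in them. In that case they admit the same Betti tables of modules in any number of variables. Two number fields with the same Betti tables are isomorphic.
\item[\rm(b)] Let $\Sigma$ be a finite set of primes. There is a table that occurs in three variables over an infinite field exactly when the characteristic belongs to $\Sigma$, and another that occurs exactly when it does not.
\item[\rm(c)] There is an algorithm that recognizes the Betti tables of homogeneous ideals of $\QQ[x,y,z]$ if and only if there is an algorithm that decides whether a polynomial over $\ZZ$ has a rational zero.
\item[\rm(d)] For every infinite field $K$ of positive characteristic, some graded Artinian quotient of $K[x,y,z]$ has no flat graded lifting to a Noetherian local domain of characteristic $0$ with residue field $K$.
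\end{itemize}
\end{corollary}
\begin{proof}
Parts (a) and (c) follow from Theorem \ref{main} and the preceding paragraph. For number fields, the minimal polynomials of primitive elements show that each field embeds in the other. Over $\QQ$, a system is equivalent to a single equation by summing squares. For (b), let $N$ be the product of the primes in $\Sigma$ and use the equations $N=0$ and $NX=1$. For (d), take a quotient whose table is the first one of (b), with $\Sigma$ consisting of the characteristic of $K$. A flat graded lifting has a free resolution with the same table. This resolution stays minimal over the field of fractions, because the table is ghost-free. That contradicts (b).
\end{proof}

\begin{remark}
The preprint \cite{OA} states that no algorithm decides whether a polynomial over $\ZZ$ has a rational zero. Granting this, Corollary \ref{consequences}(c) shows that the Betti tables of ideals of $\QQ[x,y,z]$ have no characterization that an algorithm can check, in contrast with their extremal Betti numbers \cite{HSV}. It also bears on the theorem of \cite{Er1} that the Betti tables of modules within given degree bounds form a finitely generated semigroup. Over $\QQ$ the generators then cannot be computed from the bounds, since they would decide membership.
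\end{remark}

\begin{remark}
Theorem \ref{main} fails in two variables. A nonzero homogeneous ideal of $K[x,y]$ is principal, or is the product of a form and an ideal of height two. The Hilbert--Burch matrix of the latter can be replaced by a bidiagonal matrix of powers of $x$ and $y$ with the same degrees, see \cite[Chapter 3]{Ei}. So the possible tables do not depend on $K$.
\end{remark}

\begin{example}
Let $\M$ be the Fano matroid, so that $r=7$ and $m=8$. It is representable exactly in characteristic $2$. Without any use of Theorem \ref{mnev}, the word $\ww(\M)$ yields the Betti table of an Artinian quotient of $\overline{\FF}_2[x,y,z]$ that belongs to no module in any other characteristic. Similarly, the equation $X^2+1=0$ yields a table that occurs in $\mathbb C[x,y,z]$ but not in $\mathbb R[x,y,z]$. These tables are very large, and we do not know how small such examples can be.
\end{example}

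\end{document}
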